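\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{pr}[teo]{Proposition}
\newtheorem{q}{Question}
\newtheorem{bigteo}{Theorem}
\renewcommand{\thebigteo}{\Alph{bigteo}}
\theoremstyle{definition}
\newtheorem{de}[teo]{Definition}
\newcommand{\Diff}{\operatorname{Diff}^1(M)}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\fM}{\mathfrak M}

\title[Minimality in any center dimension]{Minimality of the strong unstable lamination in any center dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for a $C^1$-generic diffeomorphism, the strong unstable lamination of every partially hyperbolic quasi-attractor is minimal. The center bundle may have any dimension, it need not split, and no strong stable bundle is required. In particular, both strong foliations of a generic transitive partially hyperbolic diffeomorphism are minimal.
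\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a transitive hyperbolic attractor, finitely many iterates of any unstable manifold form a dense set. In a partially hyperbolic attractor only the strong unstable leaves are available at every point, and orbits may separate in many other directions. The minimality problem asks whether these leaves still fill the attractor.

The problem has been studied mostly for one-dimensional center bundles. Bonatti, D\'iaz and Ures \cite{BDU}, and then Rodriguez Hertz, Rodriguez Hertz and Ures \cite{HHU}, showed that one of the two strong foliations is minimal for an open and dense set of robustly transitive diffeomorphisms. Nobili \cite{N} proved the analogous alternative for attractors, and asked whether one of the two minimalities can fail. Crovisier, Potrie and Sambarino \cite{CPS} proved that generically there are finitely many minimal unstable laminations. Recently Crovisier and Potrie \cite{CP}, using work of Avila, Crovisier and Wilkinson \cite{ACW}, obtained the minimality of both foliations.

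These arguments depend on the center being a line. For a larger center there are sufficient conditions for robust minimality \cite{PS} and results on almost every leaf \cite{ACN}. Here we solve the generic problem with no assumption on the center bundle.

\section{Statement of the results}

Let $M$ be a closed Riemannian manifold of dimension $d$ and let $f\in\Diff$. A compact invariant set $\Lambda$ has a \emph{strong unstable bundle} if it has a dominated splitting $T_\Lambda M=E^u\oplus E^{cs}$ in which $E^u$ is uniformly expanded and $u=\dim E^u$ satisfies $1\le u<d$. Each $x\in\Lambda$ then has a strong unstable leaf $\cF^u(x)$ \cite{HPS}.

If $\Lambda$ is nonempty and contains these leaves, we call it a \emph{$u$-lamination}. It is \emph{$f$-minimal} if it contains no smaller $u$-lamination. As in \cite{N}, it is \emph{$u$-minimal} if it has the stronger property that, for some $k\ge1$,
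$$\bigcup_{i=1}^k\overline{\cF^u(f^i(x))}=\Lambda\qquad\text{for every }x\in\Lambda .$$

A \emph{trap} is a nonempty open set $W$ with $f(\overline W)\subset W$. A \emph{quasi-attractor} is a chain transitive compact invariant set with a basis of neighborhoods made of traps. Every transitive attractor is a quasi-attractor, and every trap contains a quasi-attractor. A quasi-attractor with a strong unstable bundle is a $u$-lamination.

\begin{bigteo}[local case]\label{A}
There is a residual set $\cR\subset\Diff$ such that, for every $f\in\cR$:
\begin{enumerate}
\item every $f$-minimal $u$-lamination is a quasi-attractor and a homoclinic class, and every $u$-lamination contains only finitely many $f$-minimal ones;
\item every quasi-attractor with a strong unstable bundle is $u$-minimal.
\end{enumerate}
\end{bigteo}

\begin{bigteo}[global case]\label{B}
Let $M$ be connected and let $f\in\cR$ be chain transitive. If $M$ has a strong unstable bundle, then every strong unstable leaf is dense in $M$. In particular, if $f$ is partially hyperbolic with splitting $E^s\oplus E^c\oplus E^u$, then both strong foliations are minimal, whatever the dimension of $E^c$.
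\end{bigteo}

Thus the generic alternative of \cite{N} always holds on the unstable side. Moreover, in no center dimension is there an open set of transitive partially hyperbolic diffeomorphisms on which one of the two minimalities fails. Our statements are generic. They do not contain the robust statements of \cite{CP}; see Section~\ref{final}.

The proof follows discs tangent to the successive bundles of the finest dominated splitting. Roughly, a disc is \emph{free} if it stays in the region under study and crosses no stable manifold. We first show that, after a perturbation, every free disc has exponentially many orbits that expand the next bundle almost conformally (Section~\ref{expansion}). So a disc, once slightly thickened, grows into a disc of the next dimension. We then descend through the dimensions: if all the larger discs reach a target, tiny translations steer all the smaller ones to it (Section~\ref{criterion}). At each step a single perturbation has to work for all discs. We obtain it by scattering small perturbations at random (Section~\ref{perturbation}).

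Several ideas come from earlier work. Looking for an orbit with center expansion in each disc goes back to \cite{PS}, and perturbing all unstable leaves at once to \cite{CPS}. Exchanging directions where domination fails is the method of Ma\~n\'e and Bochi--Viana \cite{BV}, which Bochi \cite{Bo} used to make cocycles nearly conformal. Random perturbations combined with a union bound appear in \cite{MY,ACW0}.

\section{Preliminaries}

We write $B_\beta(X)$ for the $\beta$-neighborhood of $X$. A compact invariant set is \emph{dominated at $i$} if it has a dominated splitting whose more expanded bundle has dimension $i$. For a linear map $A$, let $\sigma_1(A)\ge\dots\ge\sigma_d(A)$ be its singular values, and put
$$\ell_i(A)=\log\|\wedge^iA\|,\qquad \Gamma_i(A)=\log\big(\sigma_i(A)/\sigma_{i+1}(A)\big).$$

We use two known facts. The first is Theorem A of \cite{BG}. The second is Proposition 1.4 of \cite{C}, whose proof gives the uniform size.

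\begin{teo}\label{known}
Let $f\in\Diff$.
\begin{enumerate}
\item A compact invariant set is dominated at $i$ if and only if there are $\eta,C>0$ with $\Gamma_i(Df^n(x))\ge\eta n-C$ for all its points $x$ and all $n\geq1$.
\item Let $\mu$ be a hyperbolic ergodic measure with $j$ positive exponents, whose splitting into unstable and stable spaces is dominated. Then some point of $\operatorname{supp}\mu$ is a limit of hyperbolic periodic points of unstable dimension $j$ whose orbits converge to $\operatorname{supp}\mu$ and whose local stable manifolds have uniform size. (If $j=d$, then $\mu$ is carried by a source.)
\end{enumerate}
\end{teo}

\subsection{$C^1$-Generic dynamics}
Let $\cB$ be the family of finite unions of balls from a countable base of $M$.

\begin{teo}\label{generic}
For generic $f\in\Diff$ the following hold.
\begin{enumerate}
\item Periodic points are hyperbolic. A chain recurrence class that contains a periodic point is its homoclinic class.
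\item Every neighborhood of the closure of the unstable manifold of a periodic orbit contains a trap.
\item Let $O\in\cB$. If one of the following conditions fails for $f$, it fails near $f$: $O$ contains a trap; $O$ contains two disjoint traps; $O$ contains a trap whose maximal invariant set is dominated at a given $i$; $O$ contains a trap whose closure misses the continuation of a given periodic point.
\end{enumerate}
\end{teo}

Items (1) and (2) follow from the Kupka--Smale theorem and \cite{BC,MP}. Item (3) holds because it concerns countably many open conditions, and the boundary of an open set is nowhere dense.

A trap $W$ of $f$ is \emph{tame} if every diffeomorphism that is $C^1$-close enough to $f$ on $\overline W$ has at most one quasi-attractor in $W$. Let $\cT_f$ be the union of the tame traps. The set $\{(f,x):x\in\cT_f\}$ is open.

\begin{lema}\label{tame}
For generic $f$, a quasi-attractor that has a neighborhood containing no other quasi-attractor lies in $\cT_f$.
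\end{lema}

\begin{proof}
Choose a trap $W\in\cB$ that contains it and no other. By Theorem~\ref{generic}(3), diffeomorphisms near $f$ have at most one quasi-attractor in $W$. If $g$ is close to $f$ only on $\overline W$, we can modify $g$ outside a neighborhood of $f(\overline W)$ to make it close everywhere. This does not change its quasi-attractors in $W$.
\end{proof}

\subsection{Frames and discs}
A \emph{frame} consists of a compact set $U$, an open set $\cU\subset\Diff$, a set $J\subset\{u,\dots,d\}$ containing $u$ and $d$, and the following data on an open neighborhood $O$ of $U$.

For each $j\in J$ there is a continuous splitting $T_OM=F_j\oplus G_j$ with $\dim F_j=j$, where $F_j$ increases and $G_j$ decreases with $j$. Thin cone fields around $F_j$ and $G_j$ are strictly invariant under $Dg$ and $Dg^{-1}$ respectively, for all $g\in\cU$.

A \emph{$j$-disc} of radius $r$ at $x$ is the image under $\exp_x$ of a Lipschitz graph through $0$ over the closed $r$-ball of $F_j(x)$ that is almost everywhere tangent to the cone around $F_j$. Exchanging $F_j$ and $G_j$ defines \emph{$j^*$-discs}. All radii are at most a small constant $r_0$. The $j$-discs of a given radius centered in $U$ form a compact space. We let the widths of the cones decrease with $j$, so that a $j$-disc contains an $i$-disc with the same center and radius whenever $i<j$ in $J$.

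There are constants $L\ge e$ and $\gamma\in(0,1)$, with $\|Dg^{\pm1}\|\le L$ on $\cU$, and a function $a:O\to[e^\gamma,L]$ with the following property. Within distance $10r_0$ of $x$, each $g\in\cU$ multiplies distances on a $u$-disc by at least $a(x)$, and multiplies the distance between two points whose images lie in a $u^*$-disc by at most $a(x)^{1-\gamma}$.

Finally, a frame specifies one of two options: either $U_g=U$ for all $g$, or $U_g=U\setminus\cT_g$ for all $g$.

By the existence of adapted metrics \cite{Go}, a compact invariant set with a strong unstable bundle has frames with $U$ and $\cU$ arbitrarily small, in which $J\setminus\{d\}$ lists all the $i\ge u$ at which the set is dominated. A countable family of frames suffices for this, and we fix one.

\begin{de}
A frame is \emph{homogeneous} if, for generic $g\in\cU$, no $u$-lamination in $U_g$ is dominated at an integer $i>u$ outside $J$.
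\end{de}

\emph{Until Section~\ref{proofs} we work in a homogeneous frame.} The symbol $C_0$ denotes constants that depend only on the frame. Along orbit segments in $O$, the cones give the following standard estimates for $j\in J$.

\begin{enumerate}[(D1)]
\item Under concatenation, $\ell_j(Dg^n)$ is additive and $\log\sigma_j(Dg^n)$ is superadditive, up to an error $C_0$.
\item Given $N$, there is $s_0>0$ such that the following holds for $n\le N$ and $s\le s_0$, with $A=Dg^n(x)$. The $n$-th image of a $j$-disc of radius $s$ at $x$ contains a $j$-disc of radius $\min\{s_0,s\sigma_j(A)/C_0\}$. The $n$-th preimage of a $j^*$-disc of radius $s$ at $g^n(x)$ contains a $j^*$-disc of radius $\min\{s_0,s/(C_0\sigma_{j+1}(A))\}$. The constant $s_0$ is locally uniform in $g$.
\end{enumerate}

\begin{lema}\label{shadow}
Let $\Delta$ be a subset of a $u$-disc whose first $n$ iterates stay near $U$, with $f^n(\Delta)$ a $u$-disc of small radius $4\rho$. Let $\Pi=\prod_{t<n}a(y_t)$, where $y_t$ is within $r_0$ of $f^t(\Delta)$. Let $D$ be a $u$-disc such that each point of $\Delta$ is within $\epsilon$ of $D$ and at distance at least $C_0\epsilon$ from its boundary. If $\epsilon\Pi^{1-\gamma}\le\rho/C_0$, there is an embedding $\iota:\Delta\to D$ with
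$$\dist(x,\iota x)\le C_0\epsilon,\qquad \dist(f^tx,f^t\iota x)\le C_0\epsilon\Pi^{1-\gamma}\quad(t\le n).$$
Moreover, $f^n\iota(\Delta)$ contains a $u$-disc of radius $3\rho$ around the point corresponding to the center.
\end{lema}

\begin{proof}
Foliate a neighborhood of $f^n(\Delta)$ by flat $u^*$-discs and pull them back. The leaf through $x\in\Delta$ contains a $u^*$-disc of radius $C_0\epsilon$, whose iterates have size at most $C_0\epsilon\Pi^{1-\gamma}$. Let $\iota x$ be its intersection with $D$.
\end{proof}

A $u$-disc has \emph{age $w$} if its first $w$ preimages under $f$ stay near $U$ and are tangent to the cone around $F_u$.

\begin{lema}\label{shapes}
Fix a small $\rho$. For each small $\xi$ there are $w\le C_0|\log\xi|$ and a family of at most $\xi^{-C_0}$ \emph{reference} $u$-discs of radius $\rho$ with the following property. Every $u$-disc of radius $2\rho$ and age $w$ contains a reference disc in its $\xi$-neighborhood, and their centers are $\xi$-close.
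\end{lema}

\begin{proof}
Group the discs of age $w$ according to the position, up to $L^{-3w}$, of the $w$-th preimage of the center. Let $D,D'$ be in one group. Take $z$ in the concentric disc of radius $\rho$ of $D'$, and join it to $z'\in D$ by a $u^*$-disc. The preimages of $z$ and $z'$ continue to lie on common $u^*$-discs. Their $w$-th preimages are within $C_0(\Pi^{-1}+L^{-2w})$ of each other, where $\Pi$ is the product of $a$ along the past of the center. Hence
$$\dist(z,z')\le C_0\Pi^{1-\gamma}(\Pi^{-1}+L^{-2w})\le C_0e^{-\gamma^2w}.$$
Take the concentric disc of radius $\rho$ in one member of each group.
\end{proof}

\subsection{Singular values}
For $j\in J\setminus\{d\}$, let $j'$ be the next element of $J$. Put
$$\chi(A)=\frac{\ell_{j'}(A)-\ell_j(A)}{j'-j},\qquad \zeta(A)=\sum_{j<i<j'}\big(\ell_i(A)-\ell_j(A)-(i-j)\chi(A)\big).$$
These measure the mean expansion and the failure of conformality in the bundle between $j$ and $j'$. The terms of $\zeta$ are nonnegative, and
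\begin{equation}\label{sv}
\chi-\zeta\le\log\sigma_{j'}\le\log\sigma_{j+1}\le\chi+\zeta,\qquad \zeta\le d^3\max_{j<i<j'}\Gamma_i .
\end{equation}
By (D1), along orbits $\chi$ is additive, $\zeta$ is subadditive and $\log\sigma_j$ is superadditive, up to a fixed constant $C_1$.

The next lemma is a variant of \cite[Proposition 7.1]{BV}.

\begin{lema}\label{swap}
Given $\varepsilon>0$, there are $\eta>0$ and $m_0$ with the following property. Let $m\ge m_0$, $\|A_t^{\pm1}\|\le L$ and $\Gamma_i(A_m\cdots A_1)<\eta m$. For all subspaces $P$ of dimension $i$ and $Q$ of codimension $i$, there are $R_t$ with $\|R_t-\mathrm{Id}\|\le\varepsilon$ such that $A_mR_m\cdots A_1R_1(P)\cap Q\ne\{0\}$.
\end{lema}

\begin{proof}
Let $A=A_m\cdots A_1$. Choose unit vectors $v\in P$ and $w\in A^{-1}Q$ with $|Av|\le\sigma_i(A)$ and $|Aw|\ge\sigma_{i+1}(A)$. Fix $\varepsilon_1\ll\varepsilon$. If the images of $\mathbb Rv$ and $\mathbb Rw$ make an angle less than $\varepsilon_1$ at some time before $m$, rotate one onto the other at that time.

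Otherwise there is $\varepsilon_2>0$, depending only on $\varepsilon$, such that at each step we can fix the image of $v$ and multiply that of $w$ by $1+\varepsilon_2$. Use $R_1$ to replace $v$ by $v+\varepsilon_1w$, and use $R_2,\dots,R_{m-1}$ for these multiplications. If $e^\eta<1+\varepsilon_2$ and $m$ is large, the resulting vector is almost parallel to the image of $w$. A small rotation $R_m$ makes it parallel.
\end{proof}

We apply it as follows. Let $P$ be the image under $X$ of its $i$ most expanded singular directions, and let $Q$ be spanned by the $d-i$ least expanded singular directions of $Z$. If $S(P)\cap Q\neq\{0\}$, the first diagonal entry of $\wedge^iS$ in the singular bases vanishes. Therefore
\begin{equation}\label{gain}
\ell_i(ZSX)\le\ell_i(Z)+\ell_i(X)-\min\{\Gamma_i(X),\Gamma_i(Z)\}+C,
\end{equation}
where $C$ depends only on $d$ and $\|S\|$.

\section{Free discs and schemes}

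\begin{de}
A $j$-disc is \emph{free} for $g$ if its forward iterates lie in $U_g$ and its interior meets no stable manifold of a hyperbolic periodic point whose unstable dimension belongs to $J\cap[u,j]$. We write $K^j_g(r)$ for the set of centers of free $j$-discs of radius $r$.
\end{de}

A disc contained in an iterate of a free disc is free. In particular $K_g^{j'}(r)\subset K_g^j(r)$. We omit $j$, and later $r$, when they are fixed.

\begin{lema}\label{usc}
Let $f\in\cU$ and $r,r',\beta>0$. The free $j$-discs of radius $r$ form a compact set, and $K_g(r)\subset B_\beta(K_f(r))$ for all $g$ that are $C^1$-close to $f$. Moreover, there are a compact set $\Xi$ and $\beta'>0$ such that
$$K_g(r)\subset B_\beta(K_f(r)),\qquad K_g(r')\cap B_{3\beta'}(\Xi)=\emptyset$$
for every $g\in\cU$ that equals $f$ on $B_{\beta'}(\Xi)$ and is $\beta'$-close to $f$ in the $C^0$ topology.
\end{lema}

\begin{proof}
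A disc fails to be free for one of three reasons: an iterate leaves $U$; an iterate enters a tame trap $W$ (under the second option); or the iterates stay in $U$ and the interior meets $W^s(p)$. In the last case, an iterate meets a $j^*$-disc contained in a small compact forward invariant local stable manifold of the orbit of $p$.

Each reason persists when the disc moves slightly and $f$ is $C^1$-perturbed. It also persists for every $g\in\cU$ that is $C^0$-close to $f$ and equals $f$ near $\overline W$, respectively near that local stable manifold. In the third case this is because the perturbed iterate is still tangent to the cones, so it still crosses the $j^*$-disc.

By compactness, finitely many reasons account for all discs of radius $r$ centered outside $B_\beta(K_f(r))$. Let $\Xi$ be the union of the closed traps and local stable manifolds involved. Discs of radius $r'$ centered in $\Xi$ fail to be free because of these same traps and periodic orbits. A second use of compactness gives $\beta'$.
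\end{proof}

We say that $g^n$ \emph{enlarges from $s$ to $s'$ at $x$} if every $j$-disc of radius $s$ at $x$ contains a set whose first $n$ iterates lie in $O$ and whose $n$-th iterate is a $j$-disc of radius $s'$ at $g^n(x)$. In that case $x\in K_g(s)$ implies $g^n(x)\in K_g(s')$. By compactness and the invariance of the cones, enlargement persists at nearby points and for $C^0$-close maps of $\cU$, provided we slightly increase $s$ and decrease $s'$.

\begin{de}
A number $r$ is a \emph{good radius} for $j$ on an open set $\cV\subset\cU$ if there is $C$ with the following property, called \emph{regrowth}. For $g\in\cV$ and $s\le r$, each $u$-disc of radius $s$ in $K_g(s)$ contains a set $\Delta$ such that, for some $n\le C(1+|\log s|)$, the set $g^n(\Delta)$ is a $u$-disc of radius $r$ and $g^n$ enlarges from $s$ to $4r$ at every point of $\Delta$.
\end{de}

Fix $j$ and a good radius $r$ on $\cV$, and write $K_g=K_g^j(r)$.

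A \emph{move} of length $n\geq1$ and radius $\rho$ from a $u$-disc $D$ is a set $\Delta\subset D$ whose first $n$ iterates stay near $U$, such that $g^n(\Delta)$ is a $u$-disc of radius $\rho$ and $g^n$ enlarges from $r$ to $r$ at each point of $\Delta$. A move from a disc in $K_g$ ends in $K_g$. A move has \emph{rates} $(\lambda,c,v)$ if $A=Dg^n(x)$ satisfies
\begin{equation}\label{rates}
\log\sigma_j(A)\ge\lambda n+C_1,\qquad\chi(A)\ge cn+C_1,\qquad\zeta(A)\le vn-C_1
\end{equation}
for all $x\in\Delta$. When $j=d$, only the first inequality is required.

\begin{de}
The map $g$ has a \emph{scheme of type} $(h,\lambda,c,v)$ if, for some $\rho\le r$, every $u$-disc of radius $\rho$ in $K_g$ has finitely many disjoint moves of radius $\rho$ and rates $(\lambda,c,v)$, whose lengths $n_k$ are uniformly bounded and satisfy
\begin{equation}\label{entropy}
\sum_ke^{-hn_k}\ge1.
\end{equation}
Let $\cS(h,\lambda,c,v)$ be the set of $g\in\cV$ with a scheme of some type $(h',\lambda',c',v')$ such that $h'>h$, $\lambda'>\lambda$, $c'>c$ and $v'<v$. We always take $h,\lambda,v>0$.
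\end{de}

Both \eqref{rates} and \eqref{entropy} are preserved when a move is replaced by its concatenations with all the moves from its final disc. A \emph{section} is a finite union of $u^*$-discs.

\begin{lema}\label{prepared}
Let $f\in\cS(h,\lambda,c,v)$ and let $\Sigma$ be a section. For every large $N$ there is $\rho>0$ such that the following holds for all small $\beta>0$. Each $u$-disc of radius $\rho$ in $B_\beta(K_f)$ has finitely many disjoint moves of radius $4\rho$, with lengths in $[N,2N]$, that satisfy \eqref{entropy}. If $y$ is within $\beta$ of such a move, of length $n$, then:
\begin{enumerate}
\item $Df^n(y)$ satisfies \eqref{rates};
\item the points $y,\dots,f^n(y)$ lie outside $B_{2\beta}(\Sigma)$;
\item $g^n$ enlarges from $r$ to $2r$ at $y$, for every $g\in\cU$ that is $\beta$-close to $f$ in the $C^0$ topology.
\end{enumerate}
Moreover, $\cS(h,\lambda,c,v)$ is open.
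\end{lema}

We call these moves \emph{prepared}.

\begin{proof}
Put $\rho=N^{-2}$ and consider first a disc in $K_f$. Apply regrowth to its concentric disc of radius $\rho/2$. Then follow all the moves of a scheme of better type until the length exceeds $N$, and apply regrowth again. The two regrowths take $O(\log N)$ steps, so \eqref{rates} and \eqref{entropy} hold with a margin. The resulting moves have radius $r$ and enlarge from $r/2$ to $4r$.

Each iterate of such a move meets each disc of $\Sigma$ at most once. So only $O(N)$ points of the final disc have met $\Sigma$. For large $N$, the final disc contains a disc of radius $5\rho$ avoiding them, and we restrict the move accordingly.

These properties persist for nearby discs and points, with radius $4\rho$ instead of $5\rho$. Compactness of the space of discs in $K_f$ gives $\beta$. If $g$ is $C^1$-close to $f$, then $K_g\subset B_\beta(K_f)$ by Lemma~\ref{usc}, and the same moves, restricted to radius $\rho$, form a scheme for $g$. The margin gives openness.
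\end{proof}

Freeness forbids contraction along a nearly conformal scheme.

\begin{lema}\label{capture}
Let $f\in\cS(h,\lambda,c,v)$. If $j<d$, then $f\in\cS(h,\lambda,-3v,v)$. If $j=d$, then $f$ has no free $d$-disc.
\end{lema}

\begin{proof}
Let $j<d$. It suffices to show that all long concatenations of moves of the scheme satisfy $\chi\ge-2vn+C_1$. Suppose not, and let $\mu$ be a limit of the empirical measures of longer and longer orbit segments that violate this bound.

The moves have bounded length. Hence there are $r'>0$ and $C$ such that every $y\in\operatorname{supp}\mu$ lies in $K_f(r')$ and satisfies
$$\log\sigma_j(Df^k(y))\ge\lambda k-C,\qquad\zeta(Df^k(y))\le vk+C\qquad(k\ge1).$$
Since $\chi$ is almost additive, some ergodic component of $\mu$ has asymptotic $\chi$-rate at most $-2v$. Its $j$-th exponent is at least $\lambda$. By \eqref{sv}, its $(j+1)$-th exponent is at most $-v$. Theorem~\ref{known}(2) now gives a stable manifold of codimension $j$ that crosses the interior of a free disc, a contradiction.

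If $j=d$ and there is a free disc, regrowth gives a $u$-disc of radius $r$ in $K_f$. The same argument, applied to any long concatenations of moves, gives a source at the center of a free disc. This is again a contradiction.
\end{proof}

\section{Perturbing all discs at once}\label{perturbation}

Fix $j<d$, a good radius $r$ on $\cV$, a map $f\in\cS(h,\lambda,c,v)$ and an integer $m\geq1$. Fix also a section $\Sigma$ that \emph{catches}: every $u$-disc whose forward orbit stays in $U_f$ has an iterate whose interior meets $\Sigma$.

Catching sections exist inside any open set that meets all $f$-minimal $u$-laminations in $U_f$. Indeed, the iterates of such a disc contain larger and larger discs, and these accumulate on an $f$-minimal $u$-lamination. It is enough to catch the discs of radius $r_0$, so compactness applies. It also shows that catching is an open condition on $f$.

\subsection{Plans}
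Take $N,\rho,\beta$ from Lemma~\ref{prepared} and put $B=B_\beta(\Sigma)$.

A $u$-disc of radius $\rho$ in $K_f$ has an iterate that meets $\Sigma$. Take a tiny piece around the intersection, iterate it $m$ more times, and apply regrowth. By compactness we get $T\ge2N$ and $\beta_1\le\beta$ with the following property. Every \emph{admissible} disc, that is, every $u$-disc of radius $\rho$ in $B_{\beta_1}(K_f)$, has a move of radius $4\rho$ and length at most $T$, called its \emph{transit}, such that:
\begin{itemize}
\item at one specified time, the \emph{visit}, which is at least $m$ steps before the end, the move lies in $B_{\beta/2}(\Sigma)$;
\item Lemma~\ref{prepared}(3) holds for it, with $\beta_1$ in place of $\beta$.
\end{itemize}
We take $T$ large in terms of the frame. Choose $r'$ so that the first $T$ iterates of $K_g$ lie in $K_g(r')$ for all $g\in\cU$. Take $\Xi$ and $\beta'$ from Lemma~\ref{usc} for $r,r',\beta_1/2$.

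The remaining parameters are an integer $H\ge T$ and a number $\tau\to0$. From now on, $C$ may depend on everything above but not on $H$ or $\tau$. Put
$$\theta=L^{-4H},\qquad\kappa=\frac{\gamma}{10\log L},\qquad n_0=\lfloor\kappa|\log\tau|\rfloor,\qquad\alpha=h\kappa .$$
Thus $L^{n_0}\le\tau^{-\gamma/10}$.

A \emph{tree} starts with an admissible disc, its root, and with the transit of that disc. At the end of each move we pass to the \emph{core}, the concentric disc of radius $\rho$ in the final disc. We then either stop, or perform the transit of the core, or branch along all its prepared moves. All of this refers to $f$. A \emph{node} is a sequence of successive moves, identified with the subset of the root that follows them.

A node \emph{escapes} if its core is not admissible, or if a point ending in the core comes within $2\beta'$ of $\Xi$ during the last move. A branch is always stopped when it escapes.

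A \emph{plan} is a finite tree in which every branch has at most $d$ transits, has length at least $2n_0$, and satisfies $t_0+2H\le n_0$. Here $t_0$ is the time of the visit in its last transit. We define a probability $\nu$ on the leaves by dividing the mass at each branching in proportion to $e^{-hn_k}$. By \eqref{entropy}, each prepared move multiplies the mass by at most $e^{-hn_k}$. So a node of length $n$ has mass at most $e^{-h(n-dT)}$.

Fix a maximal $\theta\tau$-separated set $\mathcal P\subset M$ and a finite set $\fM$ of \emph{marks}. To each leaf we attach:
\begin{itemize}
\item a point $x$ of the root that ends in its core (at the center, unless stated otherwise);
\item an \emph{anchor} $\omega\in\mathcal P$ within $\theta\tau$ of $f^{t_0}(x)$;
\item a mark.
\end{itemize}
Let $\tau'=10L^T\tau$. A marked set $\Omega\subset\mathcal P$ \emph{serves} the leaf if it contains the anchor, with the same mark, and if $f^t(x)$ is at distance at least $\tau'$ from $\Omega$ at all times $t\neq t_0$ during the transits.

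\begin{lema}\label{scatter}
Consider at most $\tau^{-C}$ plans, and assume that
\begin{equation}\label{budget}
\theta^{3d}|\fM|^{-2}\ge\tau^{\alpha/2}.
\end{equation}
If $\tau$ is small, there is a marked set $\Omega$, consisting of anchors of served leaves, such that:
\begin{enumerate}
\item in every plan the served leaves have mass at least $\theta^d/(C|\fM|)$;
\item the sets $f^k(B_\tau(\omega))$, for $\omega\in\Omega$ and $0\le k\le2H$, are pairwise disjoint.
\end{enumerate}
\end{lema}

\begin{proof}
Consider two leaves that separate at a node of length less than $2n_0$. Their points end up in the cores of two disjoint moves of radius $4\rho$. So at every time up to that node they are at distance at least $C^{-1}L^{-2n_0}$. This has two consequences.

First, let $t\le n_0$. The leaves for which $f^t(x)$ lies in a given ball of radius $\tau'$ have points within $C\tau L^{n_0}$ of each other. They therefore descend from one node of length at least $n_0$, and their mass is at most $C\tau^\alpha$.

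Second, call a leaf \emph{recurrent} if $\dist(f^tx,f^{t'}x)\le2\tau'$ for some $t<t'\le n_0$. Fix $t,t'$ and a node that is the first on its branch with length at least $t'$. On the $t'$-th iterate of this node, $f^{t-t'}$ contracts distances by $e^{-\gamma}$. So the points $f^{t'}x$ of its descendants that are recurrent for $t,t'$ form a set of diameter at most $C\tau$. They descend from one node of length at least $2n_0$, and have conditional mass at most $C\tau^\alpha$. Hence the recurrent leaves have total mass at most $Cn_0^2\tau^\alpha=o(1)$.

Now select each point of $\mathcal P$ independently with probability $p$, and give it a uniformly random mark. Call a leaf \emph{lucky} if it is not recurrent, its anchor is selected with the right mark, and no other selected point is within $\tau'$ of its orbit during the transits. The last condition involves at most $C\theta^{-d}$ points. For a suitable $p=\theta^d/C$, the expected mass of the lucky leaves of a plan is therefore at least $p/(3|\fM|)$.

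Changing the outcome at one point $\omega$ changes this mass by at most $c_\omega$, the mass of the leaves that pass within $\tau'$ of $\omega$ during a transit. We have $c_\omega\le Cn_0\tau^\alpha$ and $\sum c_\omega\le C\theta^{-d}$. McDiarmid's inequality \cite{McD} bounds the probability of a deviation $s$ below the mean by $\exp(-2s^2/\sum c_\omega^2)$. By \eqref{budget}, the lucky mass is thus less than $p/(6|\fM|)$ with probability at most $\exp(-\tau^{-\alpha/3})$. A union bound gives an outcome that is good for all plans. Let $\Omega$ consist of the anchors of the lucky leaves. These leaves are served, which proves (1).

For (2), let $\omega$ be the anchor of a lucky leaf. Then $f^k(B_\tau(\omega))$ is within $2\tau L^k$ of $f^{t_0+k}(x)$. If the time $t_0+k$ belongs to the transit, luck shows that this set meets $B_\tau(\omega')$ only when $k=0$ and $\omega'=\omega$. If it comes later, the set misses $B$ by Lemma~\ref{prepared}(2), whereas $B_\tau(\Omega)\subset B$.
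\end{proof}

\subsection{The perturbation}
We take $g=f\circ\Phi$, where $\Phi$ is supported in the disjoint balls of radius $\tau L^{-H}$ around the points $f^k(\omega)$, for $\omega\in\Omega$ and $0\le k<H$. On the concentric balls of half the radius, in exponential coordinates, $\Phi$ is a prescribed affine map that depends on $\omega$, its mark and $k$.

The perturbation is \emph{linear} if these maps are linear and $\varepsilon$-close to the identity. As in Franks' lemma, a bump function then makes $g$ be $C_0\varepsilon$-close to $f$ in the $C^1$ topology. In the $C^0$ topology, $g$ tends to $f$ as $\tau\to0$. Since no plan escapes before time $2n_0$, we have $g=f$ on $B_{\beta'}(\Xi)$. If $g\in\cV$, Lemma~\ref{usc} gives
\begin{equation}\label{near}
K_g\subset B_{\beta_1/2}(K_f),\qquad K_g(r')\cap B_{3\beta'}(\Xi)=\emptyset .
\end{equation}

A point is \emph{clean} if its last $H$ preimages under $g$ lie outside $B_\tau(\Omega)$. The map $\Phi$ preserves each set $f^k(B_\tau(\omega))$, $k<H$. So the $g$-orbit of a clean point agrees with its $f$-orbit until it enters $B_\tau(\Omega)$.

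By \eqref{near}, every $u$-disc of radius $\rho$ in $K_g$ is admissible. Its prepared moves contain moves of $g$ of radius $3\rho$ that avoid $B$ and end in $K_g$. We call the repetition of these moves \emph{waiting}. After waiting $H$ steps the discs are clean. From then on $g=f$ along the moves, and after $w$ more steps the discs have age $w$.

For linear perturbations we use the reference discs of Lemma~\ref{shapes} with $\xi=\tau^3$, and we may assume $w\geq H$. We build a tree on each admissible one. Apart from escapes, every branch will have at most $d$ transits, will satisfy $t_1:=t_0+2H\le n_0$, and will be stopped at the first node where
\begin{equation}\label{stop}
\Pi:=\prod_{t_1\le t<n}a(y_t)\ge(\theta\tau)^{-1}.
\end{equation}
Here $n$ is the length of the node, and $y_t$ is the position at time $t$ of the center of the move in progress. At that node $\Pi\le L^T(\theta\tau)^{-1}$ and $|\log\tau|/\log L\le n\le C_0|\log\tau|$. So the trees without escapes are plans. We apply Lemma~\ref{scatter} to them.

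\begin{lema}\label{cycles}
Assume \eqref{budget}, and let $g\in\cV$ be a linear perturbation as above, with $\tau$ small. Every clean $u$-disc of radius $\rho$ in $K_g$ has finitely many disjoint moves of radius $\rho$, called \emph{cycles}, that end in clean discs. Their lengths $n_k$ lie between $|\log\tau|/\log L$ and $C_0|\log\tau|$, and
$$\sum_ke^{-hn_k}\ge\theta^d/(C|\fM|).$$
A cycle consists of waiting, followed by a served leaf in the following sense. Count time from the root, and let $y$ be a point of the cycle.
\begin{enumerate}
\item The orbit of $y$ stays $o(1)$-close to the iterates of the leaf, and $\dist(g^ty,f^tx)\le\tau L^{-H}/4$ for $t\le t_1$.
\item It meets the support of $\Phi$ only at the times $t_0,\dots,t_0+H-1$, when it lies in the balls on which $\Phi$ is the linear map prescribed for the anchor.
\end{enumerate}
\end{lema}

\begin{proof}
Wait until the length first exceeds $w$. Each resulting disc contains a clean disc $D\subset K_g$ of radius $2\rho$ and age $w$. Its reference disc is admissible by \eqref{near}.

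\emph{The tree of this reference disc has no escape.} We claim that every point ending in the core of a node is $o(1)$-shadowed by the $g$-orbit of a point of $D$. Up to time $2n_0$ this is clear, since the error at time $t$ is at most $C\tau L^t$.

For a longer node, the error at time $t_1$ is at most $\epsilon=C\tau L^{n_0}$. The shadowing orbits have avoided $B$ since the end of the last transit, so they are clean. Moreover,
$$\epsilon\Pi^{1-\gamma}\le C\tau^\gamma L^{n_0}\theta^{-1}\le C\tau^{\gamma/2}.$$
Lemma~\ref{shadow}, applied from time $t_1$, gives shadowing $f$-orbits. They avoid $B$, so they are $g$-orbits. This proves the claim.

By Lemma~\ref{prepared}(3) and its analogue for transits, the shadowing orbits lie in $K_g$ at the end of each move and in $K_g(r')$ in between. By \eqref{near}, the node does not escape.

\emph{Served leaves give moves.} Take a served leaf and a point $\tilde x\in D$ within $\tau^3$ of $x$. Its orbit is unperturbed before time $t_0$, and is then within $2\theta\tau$ of the anchor $\omega$. The maps $f$ and $g$ agree on the first $2H$ iterates of $\omega$. Hence $\dist(g^t\tilde x,f^tx)\le3\theta\tau L^{2H}$ for $t\le t_1$.

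By \eqref{stop}, the $t_1$-th iterate of the leaf has diameter at most $\theta\tau$. Apply Lemma~\ref{shadow} from time $t_1$ with $\epsilon=4\theta\tau L^{2H}$, and keep the concentric final disc of radius $\rho$. Its points are within $C_0\epsilon$ of $g^{t_1}\tilde x$ at time $t_1$. They are within the same distance of the orbit of $\tilde x$ at all earlier times, because $g^{-1}$ contracts $u$-discs. Since $C_0\epsilon\le\tau L^{-H}/8$, this gives (1), and (2) follows from Lemma~\ref{scatter}(2) and the definition of serving.

Distinct leaves give disjoint moves. Indeed, where they separate, they shadow the concentric discs of radius $2\rho$ in two disjoint moves of radius $4\rho$. Finally, the estimate on the sum follows from \eqref{entropy} for the waiting moves, the bound on the mass of a node, and Lemma~\ref{scatter}(1).
\end{proof}

An arbitrary $u$-disc in $K_g$ becomes clean after waiting $H$ steps. If we follow this by many cycles, the initial cost is negligible. So estimates for cycles give a scheme for $g$, with an arbitrarily small loss in the type.

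\section{Expansion along free discs}\label{expansion}

We keep $j<d$ and a good radius $r$ on $\cV$. The first proposition makes schemes nearly conformal without losing entropy.

\begin{pr}\label{conformal}
For $0<\delta<v$, the open set $\cS(h,\lambda,c,\delta)$ is dense in $\cS(h,\lambda,c,v)$.
\end{pr}

\begin{proof}
If $j'=j+1$, then $\zeta=0$ and it suffices to concatenate moves. Suppose $j'>j+1$. By iteration, it is enough to prove the density of $\cS(h,\lambda,c,(1-\kappa_1)v)$ for some $\kappa_1>0$ that depends only on the frame.

\emph{The section.} Take a generic $f\in\cS(h,\lambda,c,v)$ and a small $\varepsilon>0$. By homogeneity and Theorem~\ref{known}(1), every $f$-minimal $u$-lamination in $U_f$ contains, for each $i\in(j,j')$, an orbit segment to which Lemma~\ref{swap} applies. Such a lamination is transitive, so one forward orbit passes close to all these segments.

By compactness, there are $m$ and a catching section $\Sigma$ such that the first $m$ iterates of every point near $\Sigma$ contain such a segment for each $i$. These conditions are open, so we may replace $f$ by a $C^2$ approximation. We use Section~\ref{perturbation} with $H=T$ and with a type slightly better than $(h,\lambda,c,v)$.

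\emph{The trees.} Put $C_2=1+5\gamma^{-1}\log L$ and $n_1=\lfloor n_0/(2dC_2)\rfloor$. A \emph{round} is a transit followed by prepared moves, until these have lasted $C_2n_1$ steps. Let $Z_k$ be the derivative of $f$ along the $n_1$ steps that follow the $k$-th transit.

During those steps, the points of the node that ends the $k$-th round are within $L^{-5n_1}$ of each other. As $f$ is $C^2$, the numbers $\ell_i(Z_k)$ are constant on that node up to a bounded error. Choose $i_k\in(j,j')$ that maximizes $\Gamma_i(Z_k)$ at its center.

Perform rounds until $i_l=i_k=:i$ for some $k<l$. This takes at most $d$ rounds, which end before time $n_0-2H$. Then continue with prepared moves until \eqref{stop} holds.

\emph{The perturbation.} The mark of a leaf records $i$, the time $k_-$ from the start of $Z_k$ to $t_0$, and the time $k_+$ from $t_0+m$ to the end of $Z_l$. So $|\fM|\le dn_0^2$ and \eqref{budget} holds. For $\omega\in\Omega$ with this mark, put
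$$X=Df^{k_-}(f^{-k_-}\omega),\qquad Z=Df^{k_+}(f^m\omega).$$
Lemma~\ref{swap} gives linear maps along the first $m$ iterates of $\omega$ such that the perturbed product $S$ satisfies \eqref{gain}. At the other times we prescribe the identity.

\emph{The gain.} Consider a point of a cycle. Up to time $n_0$, its orbit, that of $x$ and that of the anchor (at the corresponding times) are within $C\tau L^{n_0}$ of each other. Since $f$ is $C^2$ and $L^{n_0}\le\tau^{-1/10}$, we may compute all the products below along any of these orbits, at the cost of a bounded error in each $\ell_i$.

Write $X=X'Z_k$ and $E=\zeta(X')+\zeta(Z_k)-\zeta(X)$. The defects $\ell_s(X')+\ell_s(Z_k)-\ell_s(X)$ are nonnegative. They are bounded for $s=j,j'$, and their sum over $j<s<j'$ is $E+O(1)$. Since $\Gamma_i=2\ell_i-\ell_{i-1}-\ell_{i+1}$, we get
$$\Gamma_i(X)\ge\Gamma_i(Z_k)-2E-C.$$
Let $G=\min\{\Gamma_i(Z_k),\Gamma_i(Z_l)\}$. The maps $Z$ and $Z_l$ differ by a bounded factor, so \eqref{gain} yields
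\begin{align*}
\zeta(ZSX)&\le\zeta(X')+\zeta(Z_k)+\zeta(Z_l)-E-\max\{0,G-2E\}+C\\
&\le\zeta(X')+\zeta(Z_k)+\zeta(Z_l)-G/2+C .
\end{align*}
By \eqref{sv}, $G\ge d^{-3}\min\{\zeta(Z_k),\zeta(Z_l)\}-C$. Each of $X'$, $Z_k$ and $Z_l$ has $\zeta$ at most $v$ times its length, plus $C$. The same holds for the rest of the cycle. Hence a cycle of length $n$ satisfies
$$\zeta\le vn-\frac{vn_1}{2d^3}+C.$$
Since $n\le C_0n_1$, this lowers $v$ by a factor that depends only on the frame.

The estimates for $\log\sigma_j$ and $\chi$ lose only a bounded amount per cycle. The sum in Lemma~\ref{cycles} is at least $1/(Cn_0^2)$. These losses are absorbed by the slightly better type.
\end{proof}

Fix $v_*$ so large that all moves that are long enough satisfy the last inequality of \eqref{rates} with $v=v_*$. The second proposition turns the absence of contraction into expansion.

\begin{pr}\label{bias}
The union over $c'>0$ of the sets $\cS(h/2,\lambda/2,c',v_*)$ meets every nonempty open subset of $\cS(h,\lambda,c,v)$.
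\end{pr}

\begin{proof}
Choose $\varepsilon>0$ so that the given open set contains a $C^1$ ball of radius $4C_0\varepsilon$. Let $\delta>0$ be small. By Proposition~\ref{conformal} and Lemma~\ref{capture}, there is $f\in\cS(h,\lambda,-3\delta,\delta)$ arbitrarily close to its center.

Use Section~\ref{perturbation} with any catching section, a single mark, and trees with a single transit. Take $|\log\tau|=C_3H$ and let $H\to\infty$. Here $C_3$ depends only on the frame and on $h$. It is chosen so that $3H\le n_0$, so that \eqref{budget} holds, and so that Lemma~\ref{cycles} gives $\sum e^{-2hn_k/3}\ge1$.

At $f^k(\omega)$ we prescribe the homothety $e^\varepsilon\,\mathrm{Id}$ if $T\le k<H$, and the identity if $k<T$. The map $g$ lies in the given open set.

On each prepared move, the derivative along a cycle is the unperturbed one multiplied by the corresponding power of $e^\varepsilon$, up to an error $o(1)$. A cycle of length $n\le C_0C_3H$ therefore satisfies
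$$\log\sigma_j\ge\lambda n-o(H),\qquad\chi\ge\varepsilon H-3\delta n-o(H).$$
The constants $C_0$ and $C_3$ do not depend on $\delta$. So we may take $\delta<\varepsilon/(6C_0C_3)$, and the $\chi$-rate is positive.
\end{proof}

We now pass from each dimension to the next. Write $\cS_j$ for the sets $\cS$ defined by the $j$-discs.

\begin{pr}\label{induction}
Every nonempty open subset of $\cU$ contains a nonempty open set $\cV$ on which each $j\in J$ has a good radius $r_j$, and which has the following properties.
\begin{enumerate}
\item For each $j<d$ there are $h,\lambda,c>0$ such that $\cS_j(h,\lambda,c,\delta)$ is open and dense in $\cV$ for every $\delta>0$.
\item For each $j<d$ there are $\rho_j\le r_j/2$ and $\beta_j>0$ such that, for $g\in\cV$, every $u$-disc of radius $\rho_j$ in $B_{\beta_j}(K_g^j(r_j))$ has a move of radius $\rho_j$ that enlarges $j'$-discs from $s$ to $2s$, for all $s\le4r_{j'}$.
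\item No $g\in\cV$ has a free $d$-disc.
\end{enumerate}
\end{pr}

\begin{proof}
We go up through $J$, shrinking $\cV$ at each step. The induction hypothesis is that $j$ has a good radius $r_j$ on $\cV$ and that $\cV\subset\cS_j(h,\lambda,c,v_*)$ for some $h,\lambda>0$ and some real $c$.

For $j=u$, every small radius is good. A scheme is obtained by iterating two disjoint subdiscs for a long time.

Suppose that the hypothesis holds for some $j<d$. Propositions~\ref{bias} and \ref{conformal} allow us to assume, with new constants, that $c>0$ and $\cV\subset\cS_j(h,\lambda,c,c/4)$. Proposition~\ref{conformal} then gives (1).

Take $f\in\cV$ and its prepared moves, with $N$ large and data $\rho,\beta$. By \eqref{sv}, they satisfy $\log\sigma_{j'}\ge3cn/4$. Shrink $\cV$ around $f$ so that these moves work for all $g\in\cV$ and $K^j_g(r_j)\subset B_{\beta/2}(K^j_f(r_j))$. By (D2), item (2) holds with $\rho_j=\rho$, $\beta_j=\beta/2$ and any sufficiently small $r_{j'}\le\rho$.

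A $u$-disc of radius $s$ in $K_g^{j'}(s)$ lies in $K_g^j(s)$. Regrowth for $j$ takes $O(1+|\log s|)$ steps, and so shrinks $j'$-discs by at most a constant times a power of $s$. A further $O(1+|\log s|)$ moves as in (2) enlarge them to radius $4r_{j'}$. Thus $r_{j'}$ is a good radius. If after the regrowth we follow all the prepared moves for a long time, we obtain a scheme for $j'$ with $h,\lambda>0$. This completes the induction.

At $j=d$, Lemma~\ref{capture} gives (3).
\end{proof}

The union of these sets $\cV$ is open and dense in $\cU$. We record a first consequence.

\begin{pr}\label{periodic}
Let $f$ belong to such a set $\cV$. Let $\Lambda_n\subset U$ be quasi-attractors, not necessarily distinct, all of whose accumulation points lie in $U_f$. Then some hyperbolic periodic point belongs to infinitely many $\Lambda_n$.
\end{pr}

\begin{proof}
Suppose not. Then every limit of $j$-discs contained in the $\Lambda_n$ is free. Indeed, if its interior met $W^s(p)$ as in the definition, so would the nearby discs, and $p$ would belong to infinitely many $\Lambda_n$.

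We show by induction on $j\in J$ that $\Lambda_n$ contains a $j$-disc of radius $2r_j$ for all large $n$. This is clear for $j=u$. Assume it for some $j<d$.

For large $n$, the centers of the $j$-discs of radius $r_j$ in $\Lambda_n$ lie in $B_{\beta_j}(K_f^j(r_j))$. Some $u$-disc of radius $\rho_j$ consists of such centers, and moves preserve this property. So we can repeat Proposition~\ref{induction}(2) forever. This gives a point of $\Lambda_n$ such that every $j'$-disc at it, however small, has an iterate containing a $j'$-disc of radius $2r_{j'}$ centered in $\Lambda_n$. Every trap around $\Lambda_n$ thus contains such a disc. Passing to the limit, so does $\Lambda_n$.

For $j=d$ we obtain a free $d$-disc, which contradicts Proposition~\ref{induction}(3).
\end{proof}

\section{A criterion for minimality}\label{criterion}

Let $Y\subset M$ be open, possibly empty. A set \emph{misses at time $n$} for $g$ if it and its first $n$ iterates lie in $U_g$, and its $n$-th iterate is disjoint from $Y$. For discs, this is a closed condition on the pair formed by the disc and $g$.

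\begin{teo}[criterion for minimality]\label{hit}
Suppose that, for generic $g\in\cU$, every periodic orbit $\mathcal O\subset U$ satisfies one of the following:
\begin{itemize}
\item $W^u(\mathcal O)\not\subset U$;
\item $W^u(p)$ meets $Y$ for every $p\in\mathcal O$.
\end{itemize}
Then, for generic $g\in\cU$ and every $s>0$, there is $n$ such that no $u$-disc of radius $s$ misses at any time larger than $n$.
\end{teo}

\begin{proof}
We work in a set $\cV$ given by Proposition~\ref{induction}. Let $(S_j)$ be the conclusion with $j$-discs in place of $u$-discs. We prove that $(S_j)$ is generic in $\cV$, by descending induction on $j\in J$.

\smallskip
\emph{Step 1: discs that miss are almost free.} Let $f$ be generic. A disc that is not free either leaves $U_f$, or stays in $U$ and crosses some $W^s(p)$. In the second case it contains a disc of dimension $\dim W^u(p)$ through the intersection. By the inclination lemma, the iterates of that disc approach every compact part of $W^u(f^np)$. By hypothesis, the original disc does not miss at large times. The same holds uniformly for nearby discs and nearby maps.

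By compactness, given $s$ and $\beta_1$, there is $m_1$ such that, for all $g$ that are $C^1$-close to $f$:
\begin{equation}\label{almost}
\begin{array}{c}
\text{the center of a $j$-disc of radius $s$ that misses at a time $\ge m_1$}\\
\text{lies in }B_{\beta_1/2}(K_f^j(s)).
\end{array}
\end{equation}
There are no free $d$-discs, so $(S_d)$ holds.

Now let $j<d$ and $r=r_j$. Take a generic $f$ that satisfies $(S_{j'})$ and lies in $\cS_j(h,\lambda,c,\delta)$, where $c\le\log L$ and $\delta=\alpha c/(100d)$. We may assume $\alpha\le1$. We use Section~\ref{perturbation} with any catching section, with $H=T$, and with $N$ so large that $e^{\delta N}$ exceeds the constants $C_0^2$ below. The perturbation will be $C^1$-close to $f$, so we take $\Xi=\emptyset$ and use \eqref{almost} for the radius $r$ in place of \eqref{near}.

\smallskip
\emph{Step 2: holes.} Choose $s>0$ so small that (D2) applies to all moves and that $C_0L^Ts<\beta_1$. Choose $m_2$ so that $m_2-2N\ge m_1$ and no $j'$-disc of radius $s$ misses at a time $\ge m_2-2N$.

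By compactness there is $\varphi\in(0,s)$ with the following property. For each $k\in[m_2-2N,m_2+2N]$, every $j'$-disc of radius $s$ contains the center of a ball of radius $\varphi$ none of whose points misses at time $k$, for any $g$ that is $C^1$-close to $f$. We call this ball a \emph{hole for time $k$}.

\smallskip
\emph{Step 3: plans.} Let $n\to\infty$, and put $\tau=e^{-cn/2}$ and $\xi=L^{-4n}$. For each admissible reference disc and each integer $R\in[n+m_2,n+m_2+2N]$, build the tree with a single transit whose branches stop as soon as their length reaches $n$. Discard it if it escapes before time $2n_0$. The remaining trees are plans, and there are at most $\tau^{-C}$ of them. The marks will be vectors in $\mathbb R^d$, read in fixed exponential coordinates at the anchors.

For an escaping leaf, choose its point $x$ so that it ends outside $B_{\beta_1}(K_f)$, and give it the mark $0$.

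Consider a leaf that does not escape, of length $n'$. Let $A_1,A_2,\dots$ be the derivatives along its prepared moves, and let $z=f^{t_0}(x)$. Put
$$\varrho=Cs\prod_k\frac{C_0}{\sigma_{j'}(A_k)},\qquad\text{so that}\qquad L^{-2n}\le\varrho\le e^{-3cn/4}.$$
The constant $C$ accounts for the rest of the transit. By (D2), a $j'$-disc of radius $\varrho$ at $z$ grows, by the end of the leaf, into a $j'$-disc of radius $s$. The relevant points stay within $\beta_1$ of the orbit of $z$. Let $z'$ be the point that is sent to the center of a hole for time $R-n'$.

Pull back a $j^*$-disc of radius $\varphi/2$ at this center, along the orbit of $z'$. By \eqref{sv}, we have $\sigma_{j+1}(A_k)\le e^{2\delta n_k}\sigma_{j'}(A_k)$. So (D2) gives a $j^*$-disc $D^*$ of radius $\varrho e^{-4\delta n}$ at $z'$ that is sent into the hole. Its iterates also stay within $\beta_1$ of the orbit of $z$.

As the mark of the leaf, take a vector within $\varrho e^{-5\delta n}$ of $z'-z$. Using a grid at each dyadic scale, we can choose all marks in a set with $|\fM|\le Cne^{6d\delta n}$. By the choice of $\delta$, inequality \eqref{budget} holds.

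Take $\Omega$ from Lemma~\ref{scatter}. Near $\omega\in\Omega$, let $\Phi$ be the translation by its mark, and let $\Phi$ be the identity near the other points $f^k(\omega)$. The marks have size $O(e^{-3cn/4})=o(\tau)$. Hence $g=f\circ\Phi$ tends to $f$ in the $C^1$ topology.

\smallskip
\emph{Step 4: no disc of radius $2r$ misses at a large time for $g$.} Suppose one does. It contains a $u$-disc of radius $\rho$ whose points are centers of $j$-discs of radius $r$ that miss at the same time. By \eqref{almost}, this $u$-disc is admissible. Moves preserve this situation, as long as the remaining time is at least $m_1$.

Wait until the remaining time $R$ lies in $[n+m_2,n+m_2+2N]$. We obtain a clean $u$-disc $D$ of radius $2\rho$ and age $w$ whose points are centers of $j$-discs of radius $r$ that miss at time $R$. Up to time $2n_0$, the tree of its reference disc is $o(1)$-shadowed by $g$-orbits from $D$. By \eqref{almost} it does not escape during that time, so it is a plan. Take a served leaf, and a point $\tilde x\in D$ within $\xi$ of its point $x$.

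If the leaf escapes, its mark is $0$ and the orbit of $\tilde x$ is unperturbed. This orbit stays $o(1)$-close to that of $x$, so it ends outside $B_{\beta_1/2}(K_f)$. This contradicts \eqref{almost}.

Otherwise, $g^{t_0}(\tilde x)$ is within $C\xi$ of $z$. It is the center of a $j$-disc of radius $r'$ that misses at time $R-t_0$. The map $\Phi$ translates a piece of this disc, of size comparable to $\tau$, so that it passes within $2\varrho e^{-5\delta n}$ of $z'$. The translated piece therefore crosses $D^*$.

The forward $f$-orbit of the intersection point avoids $B_\tau(\Omega)$ until the end of the leaf. During the transit this holds because the leaf is served, and afterwards by Lemma~\ref{prepared}(2). So it is a $g$-orbit, and it enters a hole for time $R-n'$. This contradicts the fact that the disc misses.

\smallskip
\emph{Step 5: genericity.} For $g$, no $j$-disc of radius $2r$ misses at a time in $[m_3,m_3+2N]$, for some $m_3\geq m_1+2N$. This condition is open. It implies that no such disc misses at a later time. Indeed, by \eqref{almost} and one prepared move, a disc of radius $2r$ that misses at a later time yields one that misses between $N$ and $2N$ steps sooner. Thus $(S_j)$ holds for the radius $2r$ on an open and dense subset of $\cV$.

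Take a generic map in this subset, and suppose that discs of some smaller radius miss at larger and larger times. By Step 1, they accumulate on a free disc. Regrowth applies to that disc, and by continuity it gives discs of radius $2r$ that miss at larger and larger times. This contradiction proves $(S_j)$.
\end{proof}

\section{Proof of Theorems A and B}\label{proofs}

Let $\cR$ be a residual set, invariant under $f\mapsto f^{-1}$, on which Theorem~\ref{generic} and Lemma~\ref{tame} hold. We also require the generic conclusions of Proposition~\ref{periodic} and Theorem~\ref{hit} to hold on $\cR\cap\cU$, for each homogeneous frame in our countable family and each $Y\in\cB\cup\{\emptyset\}$ that satisfies the hypothesis. Fix the dimension $u$.

An $f$-minimal $u$-lamination is transitive. So, like a quasi-attractor, it is contained in every trap that it meets.

\begin{proof}[Proof of Theorem \ref{A}]
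\emph{Step 1: for $f\in\cR$, every $f$-minimal $u$-lamination lies in a tame trap.}
Suppose not. Among all counterexamples $(f,\Lambda)$, choose one that is dominated at the largest number of integers $i\ge u$. Take a small frame around it, with $U_g=U\setminus\cT_g$. For $g\in\cR\cap\cU$, every $u$-lamination in $U_g$ contains a counterexample. By maximality, the frame is homogeneous.

Only finitely many quasi-attractors of $f$ lie in $U$. Indeed, a sequence of distinct ones cannot accumulate in a tame trap, and its members are disjoint. This contradicts Proposition~\ref{periodic}.

By Lemma~\ref{tame}, $\Lambda$ is not a quasi-attractor. By minimality it contains none. So some neighborhood $O_1\in\cB$ of $\Lambda$ contains no quasi-attractor, and hence no trap. By Theorem~\ref{generic}(3), the same holds near $f$.

Shrink the frame so that $U\subset O_1$ and no $g\in\cU$ has a trap in $O_1$. By Theorem~\ref{generic}(2), the hypothesis of Theorem~\ref{hit} holds with $Y=\emptyset$. But the $u$-discs in $\Lambda$ miss at all times, a contradiction.

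\smallskip
\emph{Step 2: every $f$-minimal $u$-lamination is a quasi-attractor.}
Suppose that $\Lambda$ is not. It lies in a tame trap, which contains only one quasi-attractor. So a neighborhood $O_1\in\cB$ of $\Lambda$ contains no trap, for all maps in a neighborhood $\cU_1$ of $f$.

Among the $g$-minimal $u$-laminations in $O_1$, with $g\in\cR\cap\cU_1$, choose one that is dominated at the largest number of integers $i\geq u$. A small frame around it, now with $U_g=U$, is homogeneous. Theorem~\ref{hit} with $Y=\emptyset$ gives the same contradiction.

Suppose now that a $u$-lamination contains infinitely many $f$-minimal ones. A Hausdorff limit of them is a $u$-lamination, so it meets a tame trap. That trap would contain infinitely many quasi-attractors, which is impossible.

\smallskip
\emph{Step 3: every $f$-minimal $u$-lamination $\Lambda$ is a $u$-minimal homoclinic class.}
Take a small frame around $\Lambda$, with $U_g=U$, in which $U$ is the closure of a trap and lies in a tame trap. By Step 2, each $g\in\cR$ near $f$ has exactly one $g$-minimal $u$-lamination $\Lambda_g$ in $U$, and it is a quasi-attractor.

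Every trap of $f$ in the tame trap contains $\Lambda$. By Theorem~\ref{generic}(3), $\Lambda_g$ is dominated at no more integers than $\Lambda$. So the frame is homogeneous once $\cU$ is small. Proposition~\ref{periodic}, applied to a constant sequence, gives a periodic point $p\in\Lambda$. Thus $\Lambda$ is a homoclinic class. Theorem~\ref{generic}(3) also shows that the continuation $p_g$ belongs to $\Lambda_g$.

Let $k$ be the period of $p$, and let $V$ be an open set that meets $\Lambda$. The orbit of $\cF^u(p)$ is dense in $\Lambda$. So there is $Y\in\cB$, contained in $\bigcup_{i=1}^kf^{-i}(V)$, that meets the strong unstable leaf of each point in the orbit of $p$. After shrinking $\cU$, the same holds for the orbit of $p_g$.

Let $g\in\cR\cap\cU$, and let $q$ be a periodic point with orbit in $U$. The closure of the unstable manifold of this orbit is a $u$-lamination in $U$, so it contains $\Lambda_g$. By invariance, $\overline{W^u(q)}$ contains a point in the orbit of $p_g$. It then contains the strong unstable leaf of that point. Hence $W^u(q)$ meets $Y$, and Theorem~\ref{hit} applies.

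Given $x\in\Lambda$ and $n$ large, the local strong unstable disc at $f^{-n}(x)$ does not miss at time $n$. It stays in $U$, so $\cF^u(x)$ meets $Y$. Therefore $\cF^u(f^i(x))$ meets $V$ for some $1\le i\le k$. As $V$ is arbitrary, $\Lambda$ is $u$-minimal.

This proves (1). A quasi-attractor with a strong unstable bundle contains an $f$-minimal $u$-lamination. Two quasi-attractors that meet are equal, so (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The manifold $M$ is a quasi-attractor, so it is $u$-minimal. Let $X$ be a minimal set of the strong unstable foliation. Then $M=\bigcup_{i=1}^kf^i(X)$. The sets $f^i(X)$ are minimal sets of the foliation, so any two are equal or disjoint. Since $M$ is connected, $X=M$. The closure of any leaf contains a minimal set, so every leaf is dense. For the strong stable foliation, apply this to $f^{-1}$.
\end{proof}

\section{Final Considerations}\label{final}

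Theorem~\ref{A} has no analogue for the strong stable lamination of an attractor. The product of a Plykin attractor with a much stronger contraction lies, robustly, in a normally contracted surface. Each strong stable leaf meets it in at most one point.

For each $\varepsilon>0$, the $\varepsilon$-density of all strong unstable leaves is an open condition. By Theorem~\ref{B}, it holds on an open and dense set of robustly transitive diffeomorphisms with a strong unstable bundle. The translations in Section~\ref{criterion} depend on the size of the target, however, so our proof does not give robust minimality.

\begin{q}
Is the strong unstable foliation minimal on a $C^1$-open and dense set of robustly transitive partially hyperbolic diffeomorphisms, in every center dimension?
\end{q}

For a one-dimensional center and away from Anosov diffeomorphisms, the answer is positive by \cite{CP}. Our argument is also specific to the $C^1$ topology, through both Section~\ref{expansion} and the connecting lemma behind Theorem~\ref{generic}.

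\end{document}
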